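# Sup-norm estimates for $\bar\partial$ on convex domains hold in $\mathbb C^2$ and fail in $\mathbb C^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve $\bar\partial u=f$ with sup-norm estimates on every bounded convex domain in $\mathbb C^2$, with no assumption on smoothness or type. The best constant is comparable to the radius of the largest affine disc in the domain. For every $n\ge3$ we construct a smoothly bounded convex domain in $\mathbb C^n$ on which these estimates fail. They also fail on every irreducible classical Cartan domain of rank at least two. This answers questions of Fornæss–Kim and Henkin–Leiterer and proves a conjecture of Sergeev.

## 1. Introduction

A bounded domain has *sup-norm estimates* if every bounded $\bar\partial$-closed $(0,1)$-form $f$ equals $\bar\partial u$ for some $u$ with $\|u\|_\infty\le C\|f\|_\infty$. Norms are Euclidean and derivatives are distributional. We determine the dimensions in which convexity implies this property.

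### Previous results

Sup-norm estimates hold on strongly pseudoconvex domains [GL, H], on pseudoconvex domains of finite type in $\mathbb C^2$ [FeK], and on convex domains of finite type in $\mathbb C^n$ [DFF, C]. They can fail on smooth pseudoconvex domains [S, B, FoS], even with real-analytic boundary [D]. These counterexamples are not convex.

For general smoothly bounded convex domains in $\mathbb C^2$, Polking [P] proved $L^p$ estimates for $1<p<\infty$, and Range [R] proved Hölder-space and BMO estimates. In the smooth infinite-type case, sup-norm estimates were known for special families with restricted flatness [V, FLZ, K]. For example, [FLZ] treats the model $\operatorname{Re}z_2+\exp(-|z_1|^{-\alpha})<0$ for $\alpha<1$, and [K] treats profiles $F(|z_1|^2)$ with $\log F(t^2)$ integrable at $0$. Fornæss and Kim [FoK, Problem 3] asked whether the estimates hold on all bounded convex domains in $\mathbb C^2$ with $C^1$ boundary; see also [D, §1].

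In higher dimensions, Henkin and Leiterer [HL, p. 200] asked whether they hold on the classical Cartan domains of rank at least two, which are convex. Sergeev conjectured that they fail on the Lie balls of dimension at least three. See [DLT] for both problems and for estimates under other hypotheses on $f$.

### New results

Let $R_\Omega$ be the supremum of the radii of the complex affine discs contained in $\Omega$.

**Theorem A.** *There is an absolute constant $C$ with the following property. On every bounded convex domain $\Omega\subset\mathbb C^2$ there is a linear integral operator $T$ such that $\bar\partial Tf=f$ for all $\bar\partial$-closed $f\in L^1_{(0,1)}(\Omega)$, and*
$$\|Tf\|_p\le CR_\Omega\|f\|_p\qquad(1\le p\le\infty).$$

For $p=\infty$ the factor $R_\Omega$ is optimal. If $t$ is a unitary coordinate along a disc of radius $r$, any solution of $\bar\partial u=d\bar t$ restricts to $\bar t$ plus a holomorphic function, so $\|u\|_\infty\ge r$.

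**Theorem B.** *For every $n\ge3$ there is a bounded convex domain $\Omega\subset\mathbb C^n$ with $C^\infty$ boundary, strongly convex except at one point, such that:*

1. *some $\bar\partial$-closed $(0,1)$-form, continuous on $\overline\Omega$ and smooth in $\Omega$, has no bounded solution;*
2. *for each $8<p<\infty$, some $\bar\partial$-closed form in $L^p_{(0,1)}(\Omega)$ has no solution in $L^p(\Omega)$.*

**Theorem C.** *Conclusion 1 of Theorem B holds on every irreducible classical Cartan domain of rank at least two, in particular on every Lie ball of dimension at least three.*

We do not claim that the exponent $8$ is optimal.

### Method

The starting point is the work of Fu and Straube [FS] on compactness of the $\bar\partial$-Neumann operator. Their key idea is that $\bar\partial$ on a convex domain is governed by affine discs. A disc and a transversal slice span a product region inside the domain, and there forms $F\,d\bar z_1$ with $F$ holomorphic can be tested by the mean value property [FS, §4]. In the other direction, they obtain peak functions in stages, first from a supporting hyperplane and then within it [FS, Proposition 3.2].

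For Theorem A we make the two-stage peaking quantitative and use it as the weight in a Berndtsson–Andersson kernel [BA]. We integrate the kernel over the product regions, which we call towers. In $\mathbb C^2$, the antisymmetry of the determinant limits the number of towers that can influence one point.

In $\mathbb C^3$ there is no such limit. For Theorems B and C we apply the Fu–Straube test to many half-discs at once and use orthogonality where their edges meet. This use of overlapping waves is in the spirit of [F] and [BBGR].

Constants in Sections 2–4 are absolute unless indicated.

## 2. Discs in convex domains of $\mathbb C^2$

In Sections 2 and 3, $\Omega\subset\mathbb C^2$ is a bounded convex domain and $\delta$ is the distance to its boundary. For covectors $a,b$ and a vector $v$, write $b\cdot v=b_1v_1+b_2v_2$ and $[a,b]=a_1b_2-a_2b_1$.

### The disc norm

For $\zeta\in\Omega$ put
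$$P_\zeta=\{b:\operatorname{Re}b\cdot(w-\zeta)\le1\text{ for all }w\in\Omega\},\qquad \|v\|_\zeta=\max_{b\in P_\zeta}|b\cdot v|.$$
Let $\|\cdot\|_\zeta^*$ be the dual norm. By separation, $\|v\|_\zeta\le1$ exactly when $\{\zeta+tv:|t|<1\}\subset\Omega$. Thus
$$R(\zeta)=\max\{|v|:\|v\|_\zeta=1\}$$
is the radius of the largest disc centred at $\zeta$. The corresponding minimum is $\delta(\zeta)$.

The elements of $P_\zeta$ are the quotients $b/\beta(\zeta)$, where $\beta(w)=c-\operatorname{Re}b\cdot w$ is positive on $\Omega$. For such $\beta$,
$$|b\cdot v|\le\beta(\zeta)\|v\|_\zeta,\qquad |\beta(\xi)-\beta(\zeta)|\le\beta(\zeta)\|\xi-\zeta\|_\zeta.\tag{2.1}$$
Consequently, if $s=\|\xi-\zeta\|_\zeta<1$, then
$$(1-s)\|v\|_\xi\le\|v\|_\zeta\le(1+s)\|v\|_\xi.\tag{2.2}$$
In particular $R$ is locally Lipschitz. The norms, $R$ and $\delta$ change by bounded factors on the Euclidean ball $B_\zeta=B(\zeta,\delta(\zeta)/100)$.

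Choose a nearest boundary point to $\zeta$, in a Borel way. The distance from $w\in\Omega$ to the supporting hyperplane there is
$$\beta_\zeta(w)=\delta(\zeta)-\operatorname{Re}n_\zeta\cdot(w-\zeta),$$
where $n_\zeta$ is a unit covector. We have $\beta_\zeta\ge\delta$ on $\Omega$, with equality at $\zeta$. So (2.1) gives
$$\delta(z)\le(1+\|z-\zeta\|_\zeta)\,\delta(\zeta)\qquad(z\in\Omega).\tag{2.3}$$

Put $e_\zeta=(n_{\zeta,2},-n_{\zeta,1})$. Then $e_\zeta,\bar n_\zeta$ is an orthonormal basis, and
$$n_\xi\cdot e_\zeta=[n_\xi,n_\zeta]=-\,n_\zeta\cdot e_\xi.\tag{2.4}$$
With all quantities evaluated at $\zeta$,
$$\|e\|\le\frac3R,\qquad \|v\|\approx\frac{|v|}R+\frac{|n\cdot v|}\delta,\qquad |[a,b]|\lesssim\frac{\|a\|^*\|b\|^*}{R\delta}.\tag{2.5}$$
To see this, take $v_0=xe+y\bar n$ with $\|v_0\|=1$ and $|v_0|=R$. Then $|y|\le\delta$, so $\|xe\|\le2$. Also $\|\delta e\|\le1$ and $R\le|x|+\delta$. This proves the first inequality, and the others follow by expanding in the basis $e,\bar n$. In particular, the unit ball of $\|\cdot\|_\zeta$ has volume comparable to $R^2\delta^2$.

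### Towers

For $r>0$ let $\Omega_r=\{\zeta\in\Omega:r/2\le R(\zeta)\le2r\}$. For $o\in\Omega_r$ and $\Lambda\ge1$ define the tower
$$W_r(o,\Lambda)=\{\zeta\in\Omega:\ |\zeta-o|\le r/12,\ \ |n_o\cdot(\zeta-o)|\le\Lambda\delta(\zeta)\}.$$

**Lemma 1.** *Let $z\in\Omega$, $\lambda\ge1$ and $X=\{\zeta\in\Omega_r:\|z-\zeta\|_\zeta\le\lambda\}$. Then $X$ is a union of $O(\lambda^6)$ Borel sets $X'$, each containing a point $o$ such that $B_\zeta\subset W_r(o,C\lambda^2)$ for all $\zeta\in X'$.*

*Proof.* Translate so that $z=0$. For $\zeta\in X$ write $\zeta=x_\zeta e_\zeta+y_\zeta\bar n_\zeta$. Then $|x_\zeta|\le|\zeta|\le2\lambda r$ and $|y_\zeta|\le\lambda\delta(\zeta)$. Hence
$$\operatorname{Re}n_\zeta\cdot w\le(1+\lambda)\delta(\zeta)\qquad(w\in\overline\Omega).\tag{2.6}$$

Partition $X$ according to the position of $(\zeta,x_\zeta)\in\mathbb C^3$ in a grid of cubes of diameter $r/20$. There are $O(\lambda^6)$ nonempty classes $X'$. By (2.3), $\inf_{X'}\delta>0$, so we can choose $o\in X'$ with $\delta(o)\le2\inf_{X'}\delta$.

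Let $\zeta\in X'$ and $\mu=n_\zeta\cdot e_o$. By (2.5), $o+te_o\in\overline\Omega$ for $|t|\le r/6$. Apply (2.6) at $\zeta$ to these points, and at $o$ to the point $\zeta$. Using (2.4), we get
$$\operatorname{Re}\big((x_o+t)\mu\big)\le(1+\lambda)\delta(\zeta)+\lambda\delta(o),\qquad -\operatorname{Re}(x_\zeta\mu)\le(1+\lambda)\delta(o)+\lambda\delta(\zeta).$$
Adding and maximizing over $t$ gives $(r/6-r/20)|\mu|\le9\lambda\delta(\zeta)$. Therefore
$$|n_o\cdot(\zeta-o)|\le|x_\zeta\mu|+|y_\zeta|+|y_o|\lesssim\lambda^2\delta(\zeta).$$
The same bound, with a larger constant, holds at every $\xi\in B_\zeta$. Finally, $\delta(\zeta)\le2r$ gives $|\xi-o|\le r/20+r/50<r/12$. ∎

We also need to know how much $\Omega$ must be enlarged to contain a bigger disc. Define
$$s_r(\zeta)=\min_{|v|=8r}\ \max_{|t|\le1}\ \operatorname{dist}(\zeta+tv,\Omega).$$
This function is 1-Lipschitz. Since $\Omega+B(0,s)\subset\zeta+(1+s/\delta(\zeta))(\Omega-\zeta)$, we have $8r\le(1+s_r/\delta)R$. Thus
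$$s_r\ge3\delta\quad\text{on }\Omega_r.\tag{2.7}$$

**Lemma 2.** *For $W=W_r(o,\Lambda)$, each of the integrals*
$$\int_W\frac{\beta_\zeta(o)}{\delta(\zeta)^3}\,dV(\zeta),\qquad \int_{W\cap\Omega_r}\frac{dV}{\delta\,s_r},\qquad \int_{W\cap\Omega_r}\frac{|\nabla\log R|}{\delta}\,dV$$
*is $O(\Lambda^3r^2)$.*

*Proof.* Write $\zeta=q+\tau\bar n_o$, where $q=o+\sigma e_o$ and $|\sigma|\le r/12$. Then $\|q-o\|_o\le1/2$. So $q\in\Omega$, $\beta_\zeta(o)\le2\beta_\zeta(q)$ and $\|e_o\|_q\le12/r$. It suffices to bound the three integrals in $\tau$ by $C\Lambda^3$ for almost every $q$. On $W$ we have $|\tau|\le\Lambda\delta$ and $|\tau|\le r$.

Use polar coordinates $\tau=te^{i\varphi}$. On a fixed ray write $\zeta(t)$ and $\delta(t)$ for $0\le t<t^*$, where $t^*$ is the exit time from $\Omega$. Put
$$J=\{t:\ t\le\Lambda\delta(t),\ \zeta(t)\in\Omega_r\}.$$
Since $\delta(t)\le t^*-t$, the set $J$ is compact and $t^*-t\ge t^*/(1+\Lambda)$ on $J$.

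*First integral.* The affine function $\beta_{\zeta(t)}$ touches $\delta$ from above at $\zeta(t)$. Hence $\beta_{\zeta(t)}(q)=\delta(t)-t\delta'(t)$ for almost every $t$. So $t/\delta(t)$ is increasing, and
$$\int_{t\le\Lambda\delta}\frac{\beta_{\zeta(t)}(q)}{\delta^3}\,t\,dt=\int_{t\le\Lambda\delta}\frac t\delta\Big(\frac t\delta\Big)'dt\le\frac{\Lambda^2}2.$$

*Second integral.* It suffices to show $\int_Jdt/s_r\lesssim\Lambda$, and we may assume $J\ne\emptyset$. Let $t_2=\max J$. Let $t_1=\max(J\cap[0,t_2/2])$, with $t_1=0$ if this set is empty. By (2.7), $s_r\ge t/\Lambda$ on $J$, so the intervals $[t_1/2,t_1]$ and $[t_2/2,t_2]$ contribute $O(\Lambda)$.

The remaining points of $J$ have $t<t_1/2$. It is enough to prove $s_r(\zeta(t))\ge t_1/(2\Lambda)$ for them. Write
$$\zeta(t_1)=(1-\alpha)\zeta(t)+\alpha\zeta(t_2),\qquad \frac{t_1}{2t_2}\le\alpha\le\frac12.$$
If the bound fails, then $s:=s_r(\zeta(t))<\alpha\delta(t_2)$. By convexity, $(1-\alpha)w+\alpha\zeta(t_2)\in\Omega$ whenever $\operatorname{dist}(w,\Omega)\le s$. Apply this to the disc defining $s_r(\zeta(t))$. It gives $R(\zeta(t_1))\ge4r$, contradicting $t_1\in J$.

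*Third integral.* Let $g=-\log R$. At a point of differentiability write $dg(v)=\operatorname{Re}b\cdot v$. Convexity gives $R(\zeta+a(w-\zeta))\ge(1-a)R(\zeta)$ for $w\in\Omega$ and $0<a<1$. Hence $b\in P_\zeta$, and in particular $|b|\le1/\delta$.

Along almost every ray it follows that $g'(t)\le1/(t^*-t)$. On the convex hull of $J$, the positive variation of $g$ is therefore at most $\log(1+\Lambda)$. The endpoint values differ by at most $\log4$. Thus $\int_J|g'|\,dt\lesssim\Lambda$, and over the slice of $W\cap\Omega_r$,
$$\int\frac{|dg(\zeta-q)|}{\delta^2}\,dA(\tau)\le\Lambda^2\int_0^{2\pi}\!\!\int_J|g'|\,dt\,d\varphi\lesssim\Lambda^3.\tag{2.8}$$

For $\zeta\in W$ and $w\in\Omega$ we have $dg(w-q)\le1+\Lambda$. So $b/(2\Lambda)\in P_q$, and $|b\cdot e_o|\lesssim\Lambda/r$. This component of $b$ contributes at most
$$C\Lambda^2r^{-1}\int_{|\tau|\le r}|\tau|^{-1}dA\lesssim\Lambda^2.$$

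For the other component $c=b\cdot\bar n_o$, let $M$ be the Minkowski functional of the slice $S=\{\tau':q+\tau'\bar n_o\in\Omega\}$. Since $b/(2\Lambda)\in P_q$,
$$\operatorname{Re}c(\tau'-\tau)\le2\Lambda M(\tau')+|dg(\zeta-q)|.$$
Averaging the positive part over $|\tau'-\tau|<\delta/2$ gives
$$\frac{|c|}\delta\lesssim\frac{|dg(\zeta-q)|}{\delta^2}+\frac\Lambda{\delta^4}\int_{|\tau'-\tau|<\delta/2}M(\tau')\,dA(\tau').$$
The first term is controlled by (2.8). In the second, the values of $\delta$ at $\tau$ and $\tau'$ are comparable and are $\gtrsim|\tau'|/\Lambda$. By Fubini's theorem its integral is at most
$$C\Lambda^3\int_S\frac{M(\tau')}{|\tau'|^2}\,dA=2\pi C\Lambda^3,$$
because $M=t/t^*$ on each ray. ∎

## 3. Proof of Theorem A

Write $v=z-\zeta$ and $\rho=\|v\|_\zeta$. Unless indicated otherwise, $R$, $\delta$ and the norms are evaluated at $\zeta$, and $\bar\partial$ acts in $\zeta$. Derivatives of Lipschitz functions are taken almost everywhere. For a covector field $G$, we write $\|\bar\partial G\|^*=\sum_j\|\partial G/\partial\bar\zeta_j\|^*$.

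### The normal weight

Fix a smooth probability density $\phi_0$ supported in $B(0,1/100)$, and put
$$\phi(\zeta,\xi)=\delta(\zeta)^{-4}\phi_0\big((\xi-\zeta)/\delta(\zeta)\big).$$
This is a probability density on $B_\zeta$, and $|\nabla_\zeta\phi|\lesssim\delta^{-5}$.

The function $\ell_\xi(w)=2-n_\xi\cdot(w-\xi)/\delta(\xi)$ has real part at least $1$ on $\Omega$. For $\xi\in B_\zeta$ we have $|\ell_\xi(\zeta)|\le3$, and hence $|\ell_\xi(z)|\gtrsim1+|n_\xi\cdot v|/\delta$. Define
$$A=\int\phi(\zeta,\xi)\frac{n_\xi}{\delta(\xi)\ell_\xi(z)}\,dV(\xi).$$
Then
$$\|A\|^*\lesssim1,\qquad 1+A\cdot v=\int\phi(\zeta,\xi)\frac{\ell_\xi(\zeta)}{\ell_\xi(z)}\,dV(\xi).\tag{3.1}$$

### The tangential weight

Fix $r\in2^{\mathbb Z}$. Choose a maximal family of points $\xi_i\in\Omega_r$ for which the balls $B(\xi_i,d_i/40)$ are disjoint, where $d_i=s_r(\xi_i)$. Since $s_r$ is 1-Lipschitz, the balls $B(\xi_i,d_i/10)$ cover $\Omega_r$. The balls $B(\xi_i,d_i/5)$ have bounded overlap, and $s_r\approx d_i$ on them. By (2.7) they are locally finite in $\Omega$. So there are Lipschitz functions $\psi_{r,i}\ge0$, supported in these larger balls, with
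$$\sum_i\psi_{r,i}=1\text{ on }\Omega_r,\qquad |\nabla\psi_{r,i}|\lesssim1/d_i.$$

By the definition of $s_r$, the domain $\Omega+B(0,d_i)$ contains no disc centred at $\xi_i$ of radius greater than $8r$. Let $P'$ be the set $P_{\xi_i}$ for this enlarged domain. Choose $b,b'\in P'$ maximizing $|[b,b']|$. By Cramer's rule, each element of $P'$ is a combination of $b$ and $b'$ with coefficients of modulus at most $1$. Hence
$$|b\cdot v|+|b'\cdot v|\ge\frac{|v|}{8r},\qquad |b|,|b'|\le\frac1{d_i}.$$

Put $m(w)=2-b\cdot(w-\xi_i)$ and $m'(w)=2-b'\cdot(w-\xi_i)$. Both have real part at least $1$ on $\Omega$. The covector
$$G_{r,i}=\frac b{m(z)}+\frac{m(\zeta)\,b'}{m(z)m'(z)}$$
is holomorphic in both variables. For $\zeta\in\Omega_r\cap B(\xi_i,d_i/5)$ we have $b/2,\,b'/2\in P_\zeta$ and $|m(\zeta)|,|m'(\zeta)|\le3$. For such $\zeta$, therefore,
$$\|G_{r,i}\|^*\lesssim1,\qquad |1+G_{r,i}\cdot v|=\left|\frac{m(\zeta)m'(\zeta)}{m(z)m'(z)}\right|\lesssim\frac1{1+|v|/R}.$$

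The functions $\theta_r=(1-|\log_2(R/r)|)_+$ sum to $1$, and $\theta_r$ is supported in $\Omega_r$. Set
$$G=\sum_{r,i}\theta_r\psi_{r,i}G_{r,i},\qquad H=1+G\cdot v=\sum_{r,i}\theta_r\psi_{r,i}(1+G_{r,i}\cdot v).$$
In these sums $\bar\partial$ falls only on the cutoffs. Thus
$$|H|\lesssim\frac1{1+|v|/R},\qquad \|\bar\partial G\|^*+|\bar\partial H|\lesssim\omega:=\sum_r\mathbf 1_{\Omega_r}\Big(|\nabla\log R|+\frac1{s_r}\Big)\lesssim\frac1\delta.\tag{3.2}$$

Combine the two weights by putting
$$Q=G+HA,\qquad \Gamma=1+Q\cdot v=H\,(1+A\cdot v).$$
Both are locally Lipschitz in $\zeta$ and holomorphic in $z$. From (3.1), (3.2), and (2.5) at the points of $B_\zeta$, we obtain
$$|\Gamma|\lesssim(1+\rho)^{-1}.\tag{3.3}$$

### The kernel

Fix $z$. Call $\xi\in\Omega$ *exceptional* if $|n_\xi\cdot(z-\xi)|<\delta(\xi)/2$. For $\xi\in B_\zeta$ define
$$\eta_\xi=\begin{cases}\dfrac{n_\xi}{n_\xi\cdot v},&\xi\text{ not exceptional},\\[3mm] \dfrac{R(\xi)^{-2}\,\bar v+\delta(\xi)^{-2}\,\overline{n_\xi\cdot v}\;n_\xi}{R(\xi)^{-2}|v|^2+\delta(\xi)^{-2}|n_\xi\cdot v|^2},&\xi\text{ exceptional}.\end{cases}$$
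In the first case $|n_\xi\cdot v|\ge\delta(\xi)/4$, so $\|\eta_\xi\|^*\lesssim1$ and $\bar\partial\eta_\xi=0$. In the second case (2.5) gives $\|\eta_\xi\|^*\lesssim\rho^{-1}$ and $\|\bar\partial\eta_\xi\|^*\lesssim\delta^{-1}\rho^{-2}$.

The average $\eta=\int\phi(\zeta,\xi)\eta_\xi\,dV(\xi)$ is locally Lipschitz for $\zeta\ne z$ and satisfies $\eta\cdot v=1$. Define
$$K=K_1\,d\bar\zeta_1+K_2\,d\bar\zeta_2=\Gamma^{20}[\eta,\bar\partial\eta]-20\,\Gamma^{19}[\eta,\bar\partial Q],$$
$$Tf(z)=\frac1{\pi^2}\int_\Omega(f_2K_1-f_1K_2)\,dV(\zeta).$$

**Lemma 3.** *We have $\int_\Omega|K|\,dV(z)\lesssim R_\Omega$ and $\int_\Omega|K|\,dV(\zeta)\lesssim R_\Omega$, uniformly in the other variable.*

*Proof.* Put
$$\epsilon(\zeta,z)=\operatorname*{avg}_{\xi\in B_\zeta}\mathbf 1_{\{\xi\text{ exceptional}\}}+\frac R\delta\operatorname*{avg}_{\xi,\xi'\in B_\zeta}|[n_\xi,n_{\xi'}]|.$$
By (2.5), $\epsilon\lesssim1$.

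Expand $[\eta,\bar\partial\eta]$ and $[\eta,\bar\partial A]$ as double integrals over $\xi,\xi'\in B_\zeta$. If neither point is exceptional, the derivative falls on $\phi$, and the bracket is $O(\delta^{-2}|[n_\xi,n_{\xi'}]|)$. For the other pairs use the last inequality of (2.5). This gives
$$|[\eta,\bar\partial\eta]|+|[\eta,\bar\partial A]|\lesssim(1+\rho^{-3})\frac\epsilon{R\delta^2}.$$
Since $\bar\partial Q=\bar\partial G+A\,\bar\partial H+H\,\bar\partial A$, estimates (3.1)–(3.3) yield
$$|K|\lesssim\frac{1+\rho^{-3}}{(1+\rho)^{19}}\cdot\frac{\epsilon+\delta\omega}{R\delta^2}.\tag{3.4}$$

We have $\epsilon+\delta\omega\lesssim1$, and the unit ball of $\|\cdot\|_\zeta$ has volume $\approx R^2\delta^2$. Hence $\int|K|\,dV(z)\lesssim R(\zeta)$. By (2.2), the same computation bounds the integral in $\zeta$ over $\{\rho\le1/2\}$ by $CR(z)$.

Now fix dyadic $\lambda\ge1$ and $r$, and take $X'$ and $o$ from Lemma 1. If $\xi$ is exceptional, (2.1) gives
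$$\delta(\xi)/2\le\beta_\xi(z)\le(1+\lambda)\beta_\xi(o).$$
Expanding in the basis $e_o,\bar n_o$ and using (2.1) and (2.5), we also have
$$|[n_\xi,n_{\xi'}]|\le|n_\xi\cdot e_o|+|n_{\xi'}\cdot e_o|\le\frac6r\big(\beta_\xi(o)+\beta_{\xi'}(o)\big).$$
Thus $\epsilon(\zeta,z)\lesssim\lambda\operatorname{avg}_{\xi\in B_\zeta}\beta_\xi(o)/\delta(\xi)$ on $X'$. Fubini's theorem and Lemma 2, with $\Lambda=C\lambda^2$, give
$$\int_{X'}\Big(\frac\epsilon{\delta^2}+\frac{|\nabla\log R|}\delta+\frac1{\delta s_r}\Big)dV\lesssim\lambda^7r^2.$$
There are $O(\lambda^6)$ sets $X'$. Summing (3.4) over the shells $\lambda/2<\rho\le\lambda$ and over $r$, we get
$$\int_{\rho>1/2}|K|\,dV(\zeta)\lesssim\sum_\lambda\ \sum_{r\le2R_\Omega}\lambda^{-19}\,r^{-1}\,\lambda^{13}r^2\lesssim R_\Omega.\qquad∎$$

By Schur's test, $\|Tf\|_p\lesssim R_\Omega\|f\|_p$ for $1\le p\le\infty$.

### The operator solves the equation

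Put $v^\perp=(-v_2,v_1)$, $\kappa=[\eta,\bar\partial\eta]$ and $\kappa'=[\eta,\bar\partial Q]$. Since $\eta\cdot v=1$, we can write
$$\eta=\bar v/|v|^2+\gamma v^\perp$$
with a scalar function $\gamma$.

Suppose first that $\gamma$ and $Q$ are smooth. Away from $z$ we have $\bar\partial\eta=\kappa v^\perp$ and $\bar\partial\Gamma=v\cdot\bar\partial Q$. It follows that
$$\bar\partial\kappa=0,\qquad \bar\partial\kappa'=\bar\partial\Gamma\wedge\kappa,\qquad \bar\partial\Gamma\wedge\kappa'=\bar\partial Q_1\wedge\bar\partial Q_2.$$
Therefore, for $\zeta\ne z$,
$$\bar\partial K=-380\,\Gamma^{18}\,\bar\partial Q_1\wedge\bar\partial Q_2=:-\pi^2\,\Pi(\zeta,z)\,d\bar\zeta_1\wedge d\bar\zeta_2.$$
Mollifying $\gamma$ and $Q$ shows that this identity holds in distributions for our Lipschitz data. The function $\Pi$ is holomorphic in $z$.

Next, $\kappa=\kappa_0+\bar\partial\gamma$, where $\kappa_0=[\bar v,d\bar v]/|v|^4$ is the Bochner–Martinelli form. The coefficient of $\bar\partial\kappa_0$ is $\pi^2$ times the point mass at $z$. Near $z$, both $\gamma$ and $K-\kappa$ are $O(|v|^{-2})$. In real dimension four, such terms produce no point mass under one differentiation. Hence
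$$T(\bar\partial U)(z)=U(z)-\int_\Omega\Pi(\zeta,z)U(\zeta)\,dV(\zeta)\tag{3.5}$$
for $U\in C_c^\infty(\Omega)$.

We have $|\Pi|\lesssim(1+\rho)^{-18}\delta^{-4}$. By (2.3) and (3.4), both $\Pi$ and $K$ are $O(\delta^{14})$ near $\partial\Omega$, locally uniformly in $z$. A cutoff argument extends (3.5) to all $U$ smooth near $\overline\Omega$, and the integral in (3.5) is holomorphic in $z$. Thus $\bar\partial T(\bar\partial U)=\bar\partial U$.

Finally, let $f\in L^1_{(0,1)}(\Omega)$ be closed. Dilation about an interior point and mollification approximate $f$ in $L^1$ by closed forms that are smooth on convex neighbourhoods of $\overline\Omega$. These forms are exact there. Since $T$ is bounded on $L^1$, we conclude that $\bar\partial Tf=f$. This proves Theorem A. ∎

## 4. The tube over the light cone

The notation of Sections 2 and 3 is no longer in force. Write $Z=(z_1,z_2,z_3)=x+iy$ and $x'=(x_1,x_2)$. Put
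$$\sigma(Z)=x_3-|x'|,\qquad \mathcal T_k=\{Z:|Z|<10,\ \sigma(Z)>1/k\}.$$
Fix $\chi\in C_c^\infty(\{t\in\mathbb C:|t-1|<1/4\})$, radial about $1$, with integral $1$.

**Proposition 4.** *There are entire functions $F_k$, indexed by the squares $k=m^2$, with the following properties.*

(a) *$|F_k(Z)|\lesssim e^{-k\sigma(Z)}$ whenever $x_1\ge1/2$.*

(b) *Let $p_0>8$ and $N>0$. For all sufficiently large $k$ and all $p\in[p_0,\infty]$, every solution of $\bar\partial u=F_k\,\chi(z_1)\,d\bar z_1$ on $\mathcal T_k$ satisfies $\|u\|_{L^p(\mathcal T_k)}\ge Nk^{-1/p}$.*

*Proof.* For $0<\omega\le1$ let
$$V_\omega=(1,\omega,\sqrt{1+\omega^2}),\qquad \theta_\omega=\frac{(1,\omega)}{\sqrt{1+\omega^2}}.$$
For $1\le j\le m$ let $I_j=((j-1)/m,\,j/m]$. Define
$$L_j(Z)=z_3-\theta_{j/m}\cdot(z_1,z_2),\qquad F_k=\sum_{j=1}^me^{-kL_j}.$$
For $x'\neq0$,
$$\operatorname{Re}L_j(Z)=\sigma(Z)+\frac{|x'|}2\Big|\theta_{j/m}-\frac{x'}{|x'|}\Big|^2.$$
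The points $\theta_{j/m}$ are $c/m$-separated on the unit circle, so summing the Gaussians proves (a). The same identity shows that $0\le kL_j(V_\omega)\le1$ for $\omega\in I_j$.

The coefficient of $y_2$ in $k(L_j-L_l)(y)$ has modulus $\gtrsim m|j-l|$. Two integrations by parts give, for $j\ne l$ and $a\in C_c^2(\mathbb R)$,
$$\Big|\int e^{ik(L_j-L_l)(y)}a(y_2)\,dy_2\Big|\lesssim\frac{\|a''\|_1}{k(j-l)^2}.\tag{4.1}$$

*Testing on one half-disc.* Let $u$ be a solution. It is smooth by ellipticity. Fix $\varepsilon>0$. By Runge's theorem there is a polynomial $h$ with $h(1)=1$ and
$$|h|\le\varepsilon\quad\text{on }\{2\le|t|\le3,\ \operatorname{Re}t\ge0\}.$$
Fix $\psi\in C_c^\infty(\{|t|<3\})$ equal to $1$ on $\{|t|\le2\}$. Fix $\gamma\in C^\infty(\mathbb R)$ equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$.

Consider $Y=(0,Y_2,Y_3)$ with
$$0<\operatorname{Re}Y_2<1/k,\qquad 2/k<\operatorname{Re}Y_3<3/k,\qquad |\operatorname{Im}Y|<1.$$
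For $k\ge4$, the half-disc $\{tV_\omega+Y:|t|\le3,\ \operatorname{Re}t\ge0\}$ lies in $\mathcal T_k$. On it,
$$\partial_{\bar t}\big[u(tV_\omega+Y)\big]=\chi(t)F_k(tV_\omega+Y).$$
As in [FS, §4], the mean value property and integration by parts give
$$F_k(V_\omega+Y)=-\int u(tV_\omega+Y)\,h(t)\,\partial_{\bar t}\big[\psi(t)\gamma(k\operatorname{Re}t)\big]\,dA(t).\tag{4.2}$$

*Averaging over half-discs.* Let $\mu$ be the product probability measure under which $\omega$, $\operatorname{Re}Y_2$ and $\operatorname{Re}Y_3$ are uniform on their intervals, and $\operatorname{Im}Y$ has a fixed smooth density compactly supported in the unit disc. Multiply (4.2) by $e^{ikL_j(\operatorname{Im}Y)}$, where $j$ is determined by $\omega\in I_j$, and integrate against $\mu$.

On the left, the $j$th term of $F_k$ becomes $e^{-kL_j(V_\omega+\operatorname{Re}Y)}\ge e^{-4}$. The other terms have modulus at most $1$, and by (4.1) they contribute $O(1/k)$ in total. So the left side has modulus at least $e^{-4}/2$ for large $k$.

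On the right there are two terms. First let the derivative fall on $\psi$, so that $|h|\le\varepsilon$. For fixed $t$ and $\operatorname{Re}Y_2$, the map
$$(\omega,\operatorname{Re}Y_3,\operatorname{Im}Y)\mapsto(z_2,z_3)=\big(t\omega+Y_2,\ t\sqrt{1+\omega^2}+Y_3\big)$$
is injective, with Jacobian of modulus $\operatorname{Re}t$. Jensen's inequality gives
$$\int|u(tV_\omega+Y)|\,d\mu\lesssim(k/\operatorname{Re}t)^{1/p}\,\|u(t,\cdot)\|_p,$$
where the norm is over the slice of $\mathcal T_k$. By Hölder's inequality in $t$, this term is $O(\varepsilon k^{1/p}\|u\|_p)$, uniformly for $p\ge8$.

Now let the derivative fall on $\gamma$. For fixed $\omega$, the substitution $Z=tV_\omega+Y$ preserves volume, and
$$L_j(\operatorname{Im}Y)=L_j(y)-y_1L_j(V_\omega).$$
The derivative contributes a factor $k$, the density of $\operatorname{Re}Y$ is $k^2$, and $|I_j|=1/m$. So this term equals $\int u\,\Theta\,dV$, with
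$$\Theta=\frac{k^3}m\sum_{j=1}^me^{ikL_j(y)}a_j(x,y).$$
Here $a_j$ vanishes outside $\mathcal T_k\cap\{|x|\le C/k\}$, and $a_j$ and its first two $y_2$-derivatives are bounded by $C_\varepsilon$. Expanding the square and using (4.1), we get $\|\Theta\|_2^2\le C_\varepsilon k^3/m$. The support of $\Theta$ has volume $O(k^{-3})$. Hence, for the dual exponent $p'$,
$$\|\Theta\|_{p'}\le C_\varepsilon k^{3/p-1/4}.$$

Combining the three estimates,
$$1\lesssim\big(\varepsilon+C_\varepsilon k^{2/p_0-1/4}\big)\,k^{1/p}\|u\|_p.$$
Since $p_0>8$, we obtain (b) by taking first $\varepsilon$ small and then $k$ large. ∎

## 5. The counterexamples

### Proof of Theorem B

We place affine copies of the sets $\mathcal T_k$ in one smooth convex domain, accumulating at a boundary point. Let $a_\nu=20^{-\nu}$ for $\nu\ge1$. Choose $k_\nu$ so that Proposition 4(b) holds with $p_0=8+1/\nu$ and $N=e^{2\nu^2}$.

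*The domain.* Write $w=(w_1,w_2,w_3,w'')\in\mathbb C^n$ and $\xi=(\operatorname{Re}w_1,\operatorname{Re}w_2)$. The variable $w''$ is absent if $n=3$. The convex Lipschitz function
$$g(\xi)=\max\{0,\ |\xi-(1,0)|+4\xi_1-2\}$$
vanishes for $|\xi|\le1/6$. It equals the second expression for $|\xi-(1,0)|\le1/2$. Convolution with even mollifiers gives smooth convex functions $g_\nu$ with
$$g\le g_\nu\le g+\frac1{40k_\nu},\qquad g_\nu=0\ \text{ for }|\xi|\le1/8.$$

Let $\vartheta$ be smooth and convex on $\mathbb R$, zero on $(-\infty,0]$, with $\vartheta'>0$ on $(0,\infty)$. Put
$$G_\nu(w)=g_\nu(\xi/a_\nu)+\vartheta(|w|^2-4a_\nu^2),\qquad \varrho=-\operatorname{Re}w_3+\sum_\nu\epsilon_\nu G_\nu,\qquad \Omega=\{\varrho<0\}.$$
Choose $0<\epsilon_\nu\le a_\nu/10$ inductively, decreasing so fast that the series converges in $C^\infty(\mathbb C^n)$ and
$$\sum_{l>\nu}\epsilon_lG_l\le\frac{\epsilon_\nu}{40k_\nu}\quad\text{on }\{|w|\le1\}.$$

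The function $\varrho$ is smooth and convex, and it tends to $+\infty$ at infinity. Its real Hessian is positive definite at every $w\ne0$. By (5.1) below, $\Omega$ is nonempty, so $d\varrho\ne0$ on $\partial\Omega$. Thus $\Omega$ has the stated geometric properties.

For each $\nu$ introduce affine coordinates $Z$ by
$$w_1=a_\nu\Big(1+\frac{z_1}{20}\Big),\qquad w_2=\frac{a_\nu z_2}{20},\qquad w_3=\epsilon_\nu\Big(2+\frac{4z_1+z_3}{20}\Big).$$
Since $g_\nu\ge g$ and all summands are nonnegative, $\varrho\ge-\epsilon_\nu\sigma(Z)/20$ everywhere.

Suppose $|Z|<10$ and $|w''|<a_\nu/2$. Then $|w|<2a_\nu$ and $|\xi/a_\nu-(1,0)|<1/2$. The functions $G_l$ with $l<\nu$ vanish there, as does the $\vartheta$ term of $G_\nu$. So on this set
$$\varrho\le\frac{\epsilon_\nu}{20}\Big(\frac1{k_\nu}-\sigma(Z)\Big).$$
In the coordinates $(Z,w'')$ we therefore have
$$\mathcal T_{k_\nu}\times\{|w''|<a_\nu/2\}\subset\Omega\subset\{\sigma>0\}.\tag{5.1}$$

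*The forms.* In the $\nu$th coordinates define
$$f_\nu=(1+z_3)^{-1}F_{k_\nu}(Z)\,\chi(z_1)\,d\bar z_1.$$
This form is closed and smooth on $\overline\Omega$. We compute $L^p$ norms with the measure $dV(Z)\,dV(w'')$. It is a constant multiple of $dV(w)$, so ratios of norms are unaffected. Constants below are independent of $\nu$.

On $\Omega$ we have $|z_2|\lesssim a_\nu^{-1}$ and $|w''|\lesssim1$. Also $d\bar z_1=20a_\nu^{-1}d\bar w_1$. Using Proposition 4(a) and integrating first in $z_3$, we obtain
$$\|f_\nu\|_p\lesssim a_\nu^{-2}k_\nu^{-1/p}\qquad(8<p\le\infty).$$
If $\bar\partial u=f_\nu$, apply Proposition 4(b) to $(1+z_3)u$ on each slice in (5.1). For $p\ge8+1/\nu$ this gives
$$\|u\|_p\gtrsim a_\nu^{\,n}e^{2\nu^2}k_\nu^{-1/p}.\tag{5.2}$$
So for each fixed $p>8$, the least possible ratio $\|u\|_p/\|f_\nu\|_p$ tends to infinity. If every closed $L^p$ form had an $L^p$ solution, the open mapping theorem would bound this ratio. This proves conclusion 2.

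For conclusion 1, given $c\in\ell^\infty$, put
$$f_c=\sum_\nu c_\nu e^{-\nu^2}f_\nu.$$
The series converges uniformly on $\overline\Omega$. By Proposition 4(a) and Cauchy's estimates, the derivatives of $f_\nu$ of order $j$ are $O(a_\nu^{-j-1})$ on each compact subset of $\Omega$. So $f_c$ is closed and smooth in $\Omega$.

Suppose every $f_c$ had a bounded solution. Then the Banach space
$$\{(c,u)\in\ell^\infty\times L^\infty(\Omega):\bar\partial u=f_c\}$$
would project onto $\ell^\infty$. By the open mapping theorem, the forms $e^{-\nu^2}f_\nu$ would have uniformly bounded solutions. This contradicts (5.2) with $p=\infty$. ∎

### Proof of Theorem C

Let $\mathcal S$ be the domain of complex symmetric $2\times2$ matrices $W$ of operator norm less than $1$. The Cayley transform
$$\begin{pmatrix}z_3+z_1&z_2\\ z_2&z_3-z_1\end{pmatrix}=(I+W)(I-W)^{-1}$$
maps $\mathcal S$ biholomorphically onto $\{\sigma>0\}$. Put $\Delta=\det(I-W)$. Then $|dz_1|\lesssim|\Delta|^{-2}$ on $\mathcal S$, and
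$$4/\Delta=(1+z_3)^2-z_1^2-z_2^2.$$

By Proposition 4(a), the closed forms
$$f_\nu=\Delta^3F_{k_\nu}(Z)\,\chi(z_1)\,d\bar z_1$$
satisfy $|f_\nu|\lesssim|\Delta|$. They are therefore uniformly bounded and continuous on $\overline{\mathcal S}$. By Cauchy's estimates they are also bounded in $C^\infty(\mathcal S)$.

If $\bar\partial u=f_\nu$, apply Proposition 4(b) to $u/\Delta^3$. Since $1/\Delta$ is bounded for $|Z|<10$, we get $\|u\|_\infty\gtrsim e^{2\nu^2}$. The preceding open mapping argument produces a closed form $f$, continuous on $\overline{\mathcal S}$ and smooth in $\mathcal S$, with no bounded solution.

Every domain $D$ in Theorem C admits linear maps $\iota:\mathcal S\to D$ and $\pi:D\to\mathcal S$ with $\pi\iota=\mathrm{id}$:

- For rectangular or symmetric matrices of size at least $2\times2$, let $\iota$ insert $W$ as the upper left block. Let $\pi$ extract and symmetrize that block.
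- For skew-symmetric matrices of size at least $4$, let $\iota(W)=\left(\begin{smallmatrix}0&W\\-W&0\end{smallmatrix}\right)\oplus0$. Let $\pi$ extract and symmetrize the block in rows $1,2$ and columns $3,4$.
- For the Lie ball in $\mathbb C^n$, $n\ge3$, use the classical linear identification of $\mathcal S$ with the three-dimensional Lie ball. Take the coordinate inclusion and projection. The projection maps the Lie ball into its slice because the Lie ball is convex and invariant under changes of sign of the coordinates.

If $u$ were a bounded solution of $\bar\partial u=\pi^*f$ on $D$, then $u\circ\iota$ would be a bounded solution for $f$ on $\mathcal S$. So $\pi^*f$ is the required form. ∎
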